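\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\pa}{\partial}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{$K$ stability on Intersections of Quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 32Q20; Secondary: 14J45, 14M10}
\keywords{K\"ahler-Einstein metrics, K-stability, resultants}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

This paper proves that every smooth Fano complete intersection of at most eight quadrics, in any dimension, carries a K\"ahler-Einstein metric.

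A $K$ stable Fano manifold carries such a metric by \cite{CDS,T2}. It is conjectured that all smooth Fano complete intersections, apart from linear spaces and quadric hypersurfaces, are $K$ stable (see \cite{CDD}). Lu \cite{Lu} looked for an effective test of this property. He computed the slope of the $K$ energy of a hypersurface along generic diagonal one parameter subgroups of the ambient projective group. To produce a metric one has to control all degenerations, in all embeddings. We do so through valuations.

Throughout, $X=\{F_1=\cdots=F_c=0\}\subset\PP^{N-1}$ is a smooth complete intersection of $c\geq2$ quadrics over $\C$, of dimension $n=N-c-1$ and index
\[
r=n+1-c\geq 1.
\]
Let $P$ be the polynomial ring in $N$ variables and $R=P/(F_1,\dots,F_c)$. For a divisorial valuation $v$ on $X$, let $A(v)$ be its log discrepancy. Let $S(v)$ be the limit, as $k\to\infty$, of the mean of $v(f)/k$ over a basis of $R_k$ adapted to $v$. By \cite{Fu,Li,LXZ} the following is equivalent to the usual definition.

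\begin{definition}
$X$ is $K$ stable if $\inf_v A(v)/S(v)>r$.
\end{definition}

Every smooth intersection of two quadrics is $K$ stable by Arezzo, Ghigi and Pirola \cite{AGP}, and every smooth intersection of three quadrics in $\PP^6$ by Abban and Zhuang \cite{AZ}. Campo, DeVleming and Duarte Guerreiro \cite{CDD} treated the general member of each multidegree, and certain intersections of three quadrics in $\PP^7$. For other complete intersections of index one see \cite{Zh,Hu}. For hypersurfaces see \cite{AZ,LX} and the references there.

We bound $S(v)$ by a resultant of the second fundamental form of $X$ at a point of the center of $v$. The main difficulty arises when $r<c$. Then $X$ can have points through which there pass too many lines, and the resultant vanishes at such points. We get around this by extending $v$ to the ambient space and giving the equations a weight $t$. The equations that spoil the resultant then cost $t/2$ each. If $v$ is an optimal destabilizing valuation, we can bound $t$ by means of the limits of the constant vector fields of $\C^N$.

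To state the result, write
\[
r=r_0+2cq,\qquad 1\leq r_0\leq 2c,\quad q\geq 0.
\]

\begin{theorem}\label{main}
$X$ is $K$ stable if $r_0>c$, or if $r_0\le c$ and
\begin{equation}\label{cond}
\left(\left\lceil\frac{c-r_0}{2}\right\rceil-1\right)r_0<2(c-r_0).
\end{equation}
\end{theorem}

\begin{theorem}\label{mainc}
A smooth Fano complete intersection of $c\geq 2$ quadrics is $K$ stable, and admits a K\"ahler-Einstein metric, in each of the following cases:
\begin{enumerate}
\item $c\leq 8$;
\item $r\leq 4$;
\item $n\leq 13$;
\item $2c-3\leq n\leq 3c+3$.
\end{enumerate}
\end{theorem}

{\bf Proof of Theorem~\ref{mainc}.} Theorem~\ref{main} applies if $r_0\leq4$ or $r_0\geq c-2$. This gives (2) and (4). In (1) and (3) the only other pairs $(c,r_0)$ are $(8,5)$ and $(9,5)$, and both satisfy \eqref{cond}. \qed

\begin{rem}
We do not prove the whole conjecture, even for quadrics. The first cases left out are nine quadrics in $\PP^{23}$ and ten in $\PP^{24}$.
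\end{rem}

\begin{rem}
Several ideas are borrowed. Lemma~\ref{det} is a form of the formula of DeMarco and Rumely \cite{DR}. Lemma~\ref{zak} is the argument of Zak's theorem on tangencies \cite{Zak}; Benoist \cite{Be} used related estimates in invariant theory. Lemma~\ref{chow} extends Tian's passage from the $K$ energy of a hypersurface to its stability \cite{T1}. The Jacobian in its proof plays the role of the gradient term in \cite{T1,Lu}. The first step of Proposition~\ref{cap} is in the spirit of the Lichnerowicz obstruction \cite{GMSY}.
\end{rem}

\section{An explicit bound for the invariant $S$}

In this section we bound $S(v)$ by a resultant.

Call $v=\ord_E$ \emph{special} if $\bar R=\operatorname{gr}_vR$ is finitely generated and the test configuration $\mathcal X$ defined by its Rees algebra is special. Then $X_0=\operatorname{Proj}\bar R$ is a klt Fano variety. By Kawamata-Viehweg vanishing, $\bar R$ is the section ring of the limit of the hyperplane class, so it is a normal Gorenstein domain. It has two gradings, the \emph{degree} and the \emph{weight}. A bar over an element denotes its initial form.

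We use the following known facts.

\begin{theorem}[{\cite[Theorems 1.2 and 1.8]{LXZ}, \cite[Theorem 1.1]{BLZ}}]\label{known}
Let $\ell$ be a linear form and $0\leq\eta<1$ a rational number with $(X,\eta\dv\ell)$ klt. Put
\begin{equation}\label{lambda}
\lambda=\inf_v\frac{A(v)-\eta v(\ell)}{S(v)},\qquad \mu=r-\eta-\lambda .
\end{equation}
If $\mu\geq0$, then $\lambda$ is a positive rational number and is attained by a special $v$. The pair $(X_0,\eta\dv\bar\ell)$ is log Fano and has the same stability threshold as $(X,\eta\dv\ell)$. For a general $G\in\bar R$ of sufficiently divisible degree, the pair
\[
\Big(X_0,\ \eta\dv\bar\ell+\frac{\mu}{\deg G}\dv G\Big)
\]
is $K$ semistable.
\end{theorem}

Fix a special $v$. We first extend it to $P$. Choose bihomogeneous generators $\bar g_j$ of $\bar R$, bihomogeneous generators $h_l$ of their relations, and monomials $\bar g^\alpha$ forming a basis of $\bar R$. A \emph{lift} is a choice of forms $g_j\in P$ whose restrictions to $X$ have initial forms $\bar g_j$. For any lift, the products $g^\alpha F^J$ form a basis of $P$. Give $g_j$ the weight of $\bar g_j$, and give each $F_i$ the weight $t$.

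\begin{definition}
A rational number $t>0$ is admissible if, for some lift and all $l$, each term in the expansion of $h_l(g)$ in this basis has weight at least that of $h_l$.
\end{definition}

The terms with $J=0$ satisfy this automatically, so all large $t$ are admissible. Let $t$ be admissible, let $w$ be the filtration of $P$ generated by the $g_j$ and $F_i$ with these weights, and let $\bar P=\operatorname{gr}_wP$. Write $u_i$ for the class of $F_i$. The relations $h_l$ hold in $\bar P/(u)$, so the classes of the $g^\alpha F^J$ span $\bar P$. By counting dimensions, they are a basis. Thus $\bar P$ is free over $\C[u]$ and $\bar P/(u)=\bar R$. In particular $\bar P$ is a normal Gorenstein domain. Summing over this basis, the total weight of $P_k$ is
\begin{equation}\label{total}
\Big((n+1)S(v)+\frac{ct}{2}+o(1)\Big)\frac{k^N}{N!}.
\end{equation}

\begin{lemma}\label{least}
For each rational $a>0$ there is a least admissible $t\geq a$. If $t>a$, then $\bar P$ is not a polynomial ring $R'[u_1,\dots,u_c]$ over a bigraded subring $R'$.
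\end{lemma}

{\bf Proof.} For a given lift the condition reads $t\geq t(g)$. Here $t(g)$ is rational, and its denominator is bounded by the degrees of the $h_l$. This proves the first claim.

Suppose $\bar P=R'[u]$. Then $R'\cong\bar R$, and we can change each $g_j$ modulo $(F)$ to a form $g_j'$ whose initial form lies in $R'$. Now $w(h_l(g'))$ is strictly larger than the weight of $h_l$. The initial forms of the $g'^\alpha F^J$ are again a basis of $\bar P$, so every term of $h_l(g')$ has strictly larger weight. Hence $t(g')<t$, which forces $t=a$. \qed

\medskip

Next we choose coordinates. Let $K$ be a sufficiently large finite extension of $\C((\pi))$, with valuation ring $\OO$ and $\ord\pi=1$. Take a linear form $x_0$ with $v(x_0)=0$. Choose an $\OO$-point of $\mathcal X$ through a general point of $X_0$. It maps to an $\OO$-point $\mathbf p$ of $X$, whose reduction $p$ lies in the center of $v$. Let
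\[
0\leq a_1\leq\cdots\leq a_n
\]
be the orders of the elementary divisors of the differential of $\mathcal X\dashrightarrow X_\OO$ at this point. They do not depend on the general point chosen. Their sum is the coefficient of $X_0$ in the relative canonical divisor. By \cite[Section 4]{BHJ},
\begin{equation}\label{sum}
a_1+\cdots+a_n=A(v).
\end{equation}

The tangent lattice of $X_\OO$ at $\mathbf p$ has a basis $e_1,\dots,e_n$ such that the $\pi^{a_l}e_l$ are a basis of the tangent lattice of $\mathcal X$. We are free to add to $e_l$ any $\OO$-combination of $e_1,\dots,e_{l-1}$. Choose linear coordinates $x_0,z_1,\dots,z_n,s_1,\dots,s_c$ over $\OO$, with $\mathbf p=[1,0,\dots,0]$ and $z$ dual to $e$, such that
\begin{equation}\label{normal}
F_i=x_0s_i+q_i(z)+(\text{terms } s_jz_l,\ s_js_{j'}).
\end{equation}
The quadrics $q_i\in\OO[z]$ are the second fundamental form at $\mathbf p$. We write $\pi^a$ for the diagonal matrix with entries $\pi^{a_l}$.

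In the Rees algebra of $w$, the elements $\pi^{-t}F_i$ form a regular sequence that cuts out the Rees algebra of $v$. So we may set $x_0=1$ and complete along the chosen point. This gives a homomorphism $\phi:P\otimes\OO\to\OO[[y_1,\dots,y_n,u_1,\dots,u_c]]$ such that
\begin{equation}\label{phi}
\begin{gathered}
\phi(f)\in\pi^{w(f)}\OO[[y,u]]\quad(f\in P\text{ homogeneous}),\qquad \phi(F_i)=\pi^tu_i,\\
\phi(z_l)\equiv\pi^{a_l}y_l \mod (u)+(y)^2 .
\end{gathered}
\end{equation}

We need a purely algebraic lemma. The \emph{order} of a finite set of polynomials or series is the least order of a maximal minor of its matrix of coefficients. If the coefficients lie in $\OO$, passing to a subset does not increase the order.

\begin{lemma}\label{det}
Let $f_1,\dots,f_e\in\OO[y_1,\dots,y_e]$ be quadratic forms with $\rho=2^{-e}\ord\Res(f)<\infty$. Let $b$ run over a monomial basis of $K[y]/(f)$. Then the products $bf^J$ of degree $k$ are a basis of $K[y]_k$, of order
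\[
d(k)=\rho\,\frac{k^e}{e!}+O(k^{e-1}).
\]
Hence $D(k)=\sum_{j\leq k}d(j)=\rho k^{e+1}/(e+1)!+O(k^e)$.
\end{lemma}

{\bf Proof.} The ring $K[y]$ is free over $K[f]$ with basis $b$, and $\deg b\leq e$. For $k>e$ the degree $k$ part of the Koszul complex of $f$ is exact. In the monomial bases its determinant is $\pm\Res(f)$, by Cayley's formula \cite[Chapter 13]{GKZ}. In the bases $bf^J$ the complex is defined and exact over $\mathbb Z$, so its determinant is $\pm1$. Comparing the two gives
\[
\sum_{i}(-1)^i\binom ei d(k-2i)=\ord\Res(f).
\]
The lemma follows by solving this difference equation. \qed

\begin{theorem}\label{bound}
Let $v$ be special, $t$ admissible and $0\leq e\leq c$. Let $M$ be a complex $n\times e$ matrix of rank $e$. Put $f_i(y)=q_i(\pi^aMy)$ and $\rho=2^{-e}\ord\Res(f_1,\dots,f_e)$, with $\rho=0$ if $e=0$. Then
\begin{equation}\label{mainineq}
(n+1)S(v)\leq A(v)+\rho+\frac{(c-e)t}{2}.
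\end{equation}
The same holds after any constant change of basis of the $F_i$.
\end{theorem}

{\bf Proof.} Assume $\rho<\infty$. Write $U=k^N/N!$ and neglect all terms that are $o(U)$. By \eqref{phi}, the total weight of $P_k$ is at most the order of the image under $\phi$ of an $\OO$-basis of $P_k\otimes\OO$. We change the basis twice.

Complete $M$ to $\tilde M\in GL_n(\C)$ and define linear forms $\zeta$ by $z=\pi^a\tilde M\zeta$. After a constant change of the $y_l$ we have $\phi(\zeta_l)\equiv y_l$ modulo $(u)+(y)^2$. Replacing the monomials in $(x_0,z,s)$ by those in $(x_0,\zeta,s)$ lowers the order by $A(v)U$, by \eqref{sum}.

Write $\zeta=(\zeta',\zeta'')$, where a single prime denotes the first $e$ entries. Use the same notation for $s$, $F$, $y$ and $u$. For $i\leq e$ we have $F_i\equiv f_i(\zeta')$ modulo $(x_0,\zeta'',s)$. Therefore the products
\begin{equation}\label{basis}
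b(\zeta')\,x_0^i\,\zeta''^{I}\,s'^{J_1}\,s''^{J_2}\,F'^{J_3}
\end{equation}
of degree $k$ form a basis over $K$. The change of basis is block triangular. By Lemma~\ref{det} it raises the order by
\[
\sum_j d(j)\binom{k-j+N-e-1}{N-e-1}=\rho U .
\]

It remains to bound the order of the image of \eqref{basis}. Give the variables $y',y'',u'',u'$ the auxiliary degrees $1,\frac54,\frac32,3$. By \eqref{normal} and \eqref{phi}, the lowest terms of the images of $\zeta,\ s',\ s'',\ F'$ are
\[
y,\quad -f(y'),\quad \pi^tu'',\quad \pi^tu' .
\]
So the lowest term of the image of \eqref{basis} is
\[
\pm\pi^{t(|J_2|+|J_3|)}\;b(y')f(y')^{J_1}\;y''^Iu''^{J_2}u'^{J_3}.
\]
These terms are linearly independent. Their wedge product is therefore the lowest component of the wedge product of the images, and their order bounds the order of the images from above.

The powers of $\pi^t$ contribute $(c-e+e/2)tU$. For fixed $(I,J_2,J_3)$, put $j=k-|I|-|J_2|-2|J_3|$. The factors $bf^{J_1}$ that occur have degree at most $2j$, so they contribute at most $D(2j)$. The sum over $(I,J_2,J_3)$ is
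\[
\int_0^k\frac{\rho(2j)^{e+1}}{(e+1)!}\cdot\frac{(k-j)^{N-e-2}}{2^e(N-e-2)!}\,dj=2\rho U .
\]
Thus the total weight of $P_k$ is at most $\big(A(v)-\rho+2\rho+(c-e/2)t\big)U$. Together with \eqref{total} this proves \eqref{mainineq}. The last statement holds because all the $F_i$ have the same weight. \qed

\section{The resultant of the second fundamental form}

In this section we estimate $\rho$. Let $T=\C^n$ be the tangent space of $X$ at $p$. Let $\bar q_i$ be the reduction of $q_i$, regarded also as a bilinear form, and put $Z=\{\bar q_1=\cdots=\bar q_c=0\}\subset T$.

\begin{lemma}\label{zak}
\begin{enumerate}
\item $\dim Z\leq\max(n-c,\,n/2)$.
\item The set of points of $Z$ where $d\bar q$ has rank less than $c$ has dimension at most $c-1$.
\item If $0\neq\Pi\subset\Pi'\subset T$ are subspaces with $\dim\Pi+\dim\Pi'>n$, then $\bar q_i(\Pi,\Pi')\neq0$ for some $i$.
\end{enumerate}
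\end{lemma}

{\bf Proof.} Since $X$ is smooth, $(x,\tau)\mapsto\sum\tau_idF_i(x)$ is a morphism from $X\times\PP^{c-1}$ to the dual projective space. It is defined by sections of $\mathcal O(1,1)$, so it is finite.

A cone of dimension $D$ in $Z$ corresponds to a $D$-dimensional union of lines of $X$ through $p$. Let $x$ lie on the line with direction $z$, and suppose that $\sum\tau_i\bar q_i(z,\cdot)$ vanishes on a subspace $\Pi'$. Then $\sum\tau_idF_i(x)$ vanishes on the span of $p$ and $\Pi'$. By finiteness, such pairs $(x,\tau)$ form a set of dimension at most
\[
c-1+n-\dim\Pi'.
\]

Taking $\Pi'=T$ gives (2). On a component of $Z$ of dimension $D>n-c$, the rank of $d\bar q$ is at most $n-D$. So $D+(c-n+D-1)\leq c-1$, which gives (1). If (3) fails, then $\Pi\subset Z$, and we obtain a set of pairs of dimension $\dim\Pi+c-1$. This is too large. \qed

\begin{prop}\label{small}
Let $v$ be special.
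\begin{enumerate}
\item If some $t\leq 2A(v)/r$ is admissible, then $A(v)>rS(v)$.
\item Suppose that $r\leq c$ and that \eqref{cond} holds. There is a constant $\lambda_0>r$, depending only on $n$ and $c$, such that $A(v)\geq\lambda_0S(v)$ whenever $t=a_n$ is admissible.
\end{enumerate}
\end{prop}

{\bf Proof.} Write $A=A(v)$, and note that $(n+1)/r=1+c/r$.

(1) By \eqref{sum}, there is an $l\leq (n+1)/2$ with $a_l+a_{n+1-l}\leq 2A/n$. Apply Lemma~\ref{zak}(3) to the spans of the first $l$ and the first $n+1-l$ basis vectors. It shows that some $q_i(\pi^ay)$ has a coefficient of order at most $2A/n$. Theorem~\ref{bound} with $e=1$ and $M$ general gives
\[
(n+1)S(v)\leq A+\frac An+\frac{(c-1)A}{r}.
\]
Since $n>r$, this proves (1).

(2) Put $D=\lfloor n/2\rfloor$ and $\varepsilon=c-\lceil n/2\rceil=\lceil(c-r)/2\rceil$. By Lemma~\ref{zak}(1), $\dim Z\leq D$. For $l>D$, the set $Z+\langle e_{D+1},\dots,e_{l-1}\rangle$ has dimension less than $l$. So we can successively modify $e_l$ by earlier basis vectors to put it outside this set. Then $L=\langle e_{D+1},\dots,e_{n-1}\rangle$ meets $Z$ only at $0$.

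Let $e=\dim L=c-\varepsilon-1$. After a general change of basis of the $F_i$, the forms $q_1,\dots,q_e$ have unit resultant on $L$. For the corresponding $M$ we get $\rho=a_{D+1}+\cdots+a_{n-1}\leq A-a_n$. Theorem~\ref{bound} with $t=a_n$ gives
\[
(n+1)S(v)\leq 2A+\frac{\varepsilon-1}{2}\,a_n .
\]
If $r<c$, then $\varepsilon\geq1$, and we use $a_n\leq A$ and \eqref{cond}. If $r=c$, then $\varepsilon=0$, and we use $a_n\geq A/n$. \qed

\medskip

For $r>c$ we need the Chow stability of a linear section of $Z$.

\begin{lemma}\label{chow}
Let $r>c$, and let $Y=\{Q_1=\cdots=Q_c=0\}\subset\PP^{r-1}$ be a smooth complete intersection of quadrics over $\C$. If $r>2c$, assume that $Y$ is $K$ stable. Let $\alpha_1,\dots,\alpha_r\geq0$ be integers with sum $W$. For a general complex $r\times c$ matrix $M$, put $\rho=2^{-c}\ord\Res\big(Q(\pi^\alpha My)\big)$. Then
\[
\rho\leq cW/r,
\]
with equality only if all the $\alpha_l$ are equal.
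\end{lemma}

{\bf Proof.} If $r=c+1$, then $Y$ consists of $2^c$ points $z$, and $W-\rho$ is the mean over them of $\max\{\alpha_l: z_l\neq0\}$. By B\'ezout's theorem, the span of $i\leq c$ coordinate points contains at most $2^{i-1}$ of them. Since $2^{i-1-c}<i/(c+1)$, this mean is at least $W/r$, and it is larger unless the $\alpha_l$ are equal.

Now let $r>c+1$. Let $\mathcal Y$ be the normalized closure of $\{Q(\pi^\alpha y)=0\}$ in $\PP^{r-1}_\OO$. We take $K$ so large that its central fiber is reduced. For a component $E$ of that fiber, put $m_E=2^{-c}\deg E$. There are a valuation $v_E$ on $Y$ and a number $\sigma_E$ such that $\ord_Ef(\pi^\alpha y)=v_E(f)+\sigma_E\deg f$ for all forms $f$.

Since $-K_Y=\mathcal O(r-2c)$, the non-Archimedean $K$ energy of $\mathcal Y$ is, by \cite[Section 7]{BHJ},
\begin{equation}\label{mab}
\mathcal M=\sum_Em_E\big(A(v_E)+(r-2c)\sigma_E\big)-(r-2c)\frac{W-\rho}{r-c}.
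\end{equation}
Here $(W-\rho)/(r-c)$ is the mean weight of the degeneration, by Mumford's formula for the Chow weight \cite{Mu}. We have $\mathcal M\geq0$, with equality only if $\mathcal Y$ is trivial. For $r>2c$ this is our hypothesis. For $r\leq2c$ it holds because $Y$ is smooth and $K_Y$ is ample or trivial \cite{Od}, \cite[Section 9]{BHJ}.

The number $A(v_E)+(r-2c)\sigma_E$ is the order along $E$ of the residue form $dz/dQ=\pi^Wdy/dQ(\pi^\alpha y)$ on the cone. At a general point of the cone over $E$, some $r-c$ of the $y_l$ are local coordinates. So this number equals $W-J_E$, where $J_E$ is the least order along $E$ of a maximal minor of the Jacobian matrix of $Q(\pi^\alpha y)$. We claim that
\begin{equation}\label{jac}
J:=\sum_E m_EJ_E\geq2\rho .
\end{equation}

Restrict the equations to a general affine $c$-plane defined over $\C$. We obtain polynomials $f_1,\dots,f_c$ over $\OO$ whose quadratic parts have a resultant of order $2^c\rho$. They have $2^c$ simple zeros, all integral, and $2^cm_E$ of these specialize to general points of $E$. The plane is transverse to $E$ at these points, so the Jacobian determinant of $f$ has order $J_E$ at these zeros.

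With $b$ as in Lemma~\ref{det}, consider the polynomials $bf^I$ with $|I|<j$. They include a basis of the polynomials of degree less than $2j$, so their order is at least $D(2j-1)$. Take their Taylor coefficients of order less than $j$ at the $2^c$ zeros. These are integral linear functionals, and they give a square block triangular matrix. Its $i$-th diagonal block is the product of two matrices. One is a direct sum of copies of the invertible matrix of values of the $b$. The other is the direct sum of the $i$-th symmetric powers of the Jacobian matrices. Hence
\[
D(2j-1)\leq 2^cJ\frac{j^{c+1}}{(c+1)!}+O(j^c).
\]
By Lemma~\ref{det} this proves \eqref{jac}.

From \eqref{mab} and \eqref{jac} we get
\[
0\leq\mathcal M\leq W-2\rho-(r-2c)\frac{W-\rho}{r-c}=\frac{cW-r\rho}{r-c}.
\]
If $r\rho=cW$, then $\mathcal Y$ is trivial. So there is only one $E$, the valuation $v_E$ is trivial, and $\sigma_E=(W-\rho)/(r-c)=W/r$. Since $\sigma_E\geq\alpha_l$ for all $l$, the $\alpha_l$ are equal. \qed

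\begin{prop}\label{large}
Let $r>c$. If $r>2c$, assume that all smooth complete intersections of $c$ quadrics of index $r-2c$ are $K$ stable. Then $X$ is $K$ stable.
\end{prop}

{\bf Proof.} If not, Theorem~\ref{known} with $\eta=0$ gives a special $v$ with $A(v)\leq rS(v)$. Take $e=c$ and $M$ general in Theorem~\ref{bound}. Then $\rho\geq cA(v)/r$.

The function $\Phi(M)=\Res(\bar q(My))$ is a polynomial of degree $c2^c$ in the entries of $M$. Give the entries of the $l$-th row the weight $a_l$. Then $2^c\rho$ is at most the weight of any monomial of $\Phi$.

Let $L\subset T$ be a general subspace of dimension $r=n-c+1$. By Lemma~\ref{zak}(2) and Bertini's theorem, $\PP(Z\cap L)$ is a smooth complete intersection in $\PP^{r-1}$. We may assume that $L=\langle e_c,\dots,e_n\rangle$. Lemma~\ref{chow} shows that $\Phi\neq0$ and that $\rho\leq c(a_c+\cdots+a_n)/r$. So equality holds everywhere:
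\[
a_1=\cdots=a_{c-1}=0,\qquad a_c=\cdots=a_n>0,\qquad \rho=ca_n .
\]
It follows that $\Phi$ does not involve the first row of $M$.

Now $\Phi(M)\neq0$ exactly when the columns of $M$ span a $c$-dimensional space that meets $Z$ only at $0$. As $\dim Z=n-c$, every vector outside $Z$ is a column of such a matrix. Hence $Z+\C e_1=Z$, and so $\bar q_i(e_1,Z)=0$ for all $i$. But $Z$ spans $T$, because $Z\cap L$ spans $L$ for general $L$. This contradicts Lemma~\ref{zak}(3). \qed

\section{The weight of the equations}

In this section we show that $t=a_n$ is admissible for an optimal $v$, apart from one borderline case.

Let $\ell,\eta,\lambda,\mu$ and $v$ be as in Theorem~\ref{known}, with $\mu\geq0$ and $\eta<c/(n+1)$. Put $\kappa=\lambda/(n+1)$. Since $\lambda\le r$, we have
\begin{equation}\label{kappa}
\kappa+\eta<1 .
\end{equation}
Let $t$ be the least admissible number that is at least $a_n$. Put $Y_0=\operatorname{Spec}\bar P$ and $C_0=\operatorname{Spec}\bar R=\{u=0\}\subset Y_0$. The weight zero part $B$ of $\bar P$ is the homogeneous coordinate ring of the center of $v$, so it is generated by $B_1$.

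The volume form of $\C^N$ specializes to a generator $\Omega$ of the canonical module of $Y_0$. It has degree $N$. By \eqref{sum}, \eqref{normal} and \eqref{phi} it has weight $A(v)+ct$.

Let $\nu$ be a divisorial valuation of the function field of $Y_0$ that is invariant under the two gradings. It may take negative values on $\bar P$. Let $A(\nu)$ be the logarithmic order of $\Omega$ along $\nu$. Let $\Sigma(\nu)$ be the limit of $N!/k^N$ times the sum of $\nu$ over an adapted basis of $\bar P_k$.

\begin{lemma}\label{ding}
Suppose that $\nu(u_i)\geq0$ for all $i$, and that $\nu\geq\sigma$ on $B_1$. Then
\[
A(\nu)\geq\kappa\Sigma(\nu)+\eta\nu(\bar\ell)+\mu\sigma .
\]
\end{lemma}

{\bf Proof.} We use \cite[Proposition 2.11]{LZ}. It says the following. Let $(V,\Delta)$ be a $K$ semistable log Fano pair of dimension $m-1$. Let $L$ be an ample Weil divisor with $-K_V-\Delta\sim_{\mathbb Q}\beta L$ and $\beta\leq m$. Then the projective cone over $(V,L)$ is $K$ semistable for the boundary given by the cone over $\Delta$ plus $(1-\beta/m)V_\infty$.

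Apply this $c$ times, starting from the pair in Theorem~\ref{known}, with $L=\mathcal O(2)$. At each step $\beta/m=\kappa/2$. We find that $\operatorname{Proj}\bar R[u_1,\dots,u_c]$ is $K$ semistable for the boundary
\[
\Big(1-\frac\kappa2\Big)\sum_i\dv u_i+\eta\dv\bar\ell+\frac{\mu}{\deg G}\dv G .
\]
Lift $G$ to $\bar P$. The $(u)$-adic filtration degenerates $\operatorname{Proj}\bar P$, with the boundary given by the same formula, to this pair. So that pair is $K$ semistable too, by openness \cite{BLX}.

On the cone, the valuative criterion \cite{Fu,Li} reads
\[
A(\nu')\geq\kappa\Sigma(\nu')+\Big(1-\frac\kappa2\Big)\sum_i\nu'(u_i)+\eta\nu'(\bar\ell)+\frac{\mu\,\nu'(G)}{\deg G}
\]
for every invariant $\nu'$. Indeed, adding the degree to $\nu'$ adds $N$ to both sides.

Let $\nu'$ be $\nu$ plus $j$ times the weight. Every term except the last is affine in $j$. By \eqref{total} and \eqref{lambda}, the coefficient of $j$ in these terms is $A(v)+ct$ on each side. For large $j$ we have $\nu'(G)\geq\sigma\deg G$, because the weight zero part of $G$ lies in $B$. The lemma follows. \qed

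\begin{lemma}\label{lnd}
Let $\xi\neq0$ be a bihomogeneous derivation of $\bar P$ of degree $-1$. Put $\deg_\xi f=\max\{j:\xi^jf\neq0\}$. Then $A(-\deg_\xi)=-1$ and $\Sigma(-\deg_\xi)\geq-1$. The last inequality is strict if $\xi\bar P_1=0$.
\end{lemma}

{\bf Proof.} The derivation is locally nilpotent. So the function field is $K_0(y)$ with $\xi=\pa/\pa y$, and $-\deg_\xi$ is the order at $y=\infty$. The form $\Omega$ is $\xi$-invariant, so it has a double pole there. This gives $A=-1$.

The sum of $\deg_\xi$ over an adapted basis of $\bar P_k$ is
\[
\sum_{j\geq1}\dim\xi^j\bar P_k\leq\sum_{j\geq1}\dim\bar P_{k-j}=(1+o(1))\frac{k^N}{N!}.
\]
If $\xi\bar P_1=0$, then $\xi$ preserves the powers of the irrelevant ideal. Suppose $\bar P$ is generated in degrees at most $g$. Then $\xi^j\bar P_k=0$ whenever $k-j<k/g$, so the limit is strictly smaller. \qed

\begin{prop}\label{cap}
Suppose that $t>a_n$. Then $\mu\leq\eta$. If $\eta=0$, there is moreover a linear form $\ell'$ with $v(\ell')=t$.
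\end{prop}

{\bf Proof.} Let $V$ be the space of constant vector fields on $\C^N$. Let $\theta$ be the maximum of $w(f)-w(\pa f)$ over $\pa\in V$ and $f\in P$. It is attained on the generators $g_j$ and $F_i$. Each $\pa$ induces a derivation $\xi_\pa$ of $\bar P$, of degree $-1$ and weight $-\theta$. These derivations commute and are not all zero. Since $X$ is smooth, some $\pa F_i$ has weight $0$, so $\theta\geq t$. In particular every $\xi_\pa$ kills $B$.

\emph{Step 1: $\theta=t$.} Otherwise each $\xi_\pa$ kills the $u_i$. Take $\xi=\xi_\pa\neq0$, and apply Lemma~\ref{ding} to $\nu=-\deg_\xi$ with $\sigma=0$. By Lemma~\ref{lnd} we get $-1\geq-\kappa-\eta$, contrary to \eqref{kappa}.

Thus $\xi_\pa u_i$ is the class of $\pa F_i$ in $B_1$. The resulting matrix $h=(\xi_\pa u_i)$ is the Jacobian matrix of $X$ restricted to the center of $v$. It has rank $c$ at every point of $\operatorname{Proj}B$.

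\emph{Step 2: the general orbit of $V$ on $Y_0$ has dimension $c$.} Consider a general point of $C_0$, with the associated points $\mathbf p$ and $p$ of Section~2. Suppose that all $\xi_\pa u_i$ vanish at this point. Then $\pa$ is tangent to the cone over $X$ at $p$. Lift it to $\pa'\in V\otimes\OO$ tangent to the cone at $\mathbf p$.

The tangent lattice of the Rees algebra of $w$ at our $\OO$-point contains $\pi^tV\otimes\OO$, because $\theta=t$. It contains $\pi^{a_n}\pa'$ by the definition of $a_n$. Since $t>a_n$, the vector $\pi^t\pa=\pi^t\pa'+\pi^t(\pa-\pa')$ reduces to zero. That is, $\xi_\pa$ vanishes at our point. So the orbits through general points of $C_0$ have dimension $c$ and are transverse to $C_0$. These orbits fill a dense subset of $Y_0$.

It follows that there are rational vector fields $\pa_1,\dots,\pa_c$ tangent to the orbits with $\pa_iu_j=\delta_{ij}$. They commute, they are bihomogeneous of degree $-2$, and
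\begin{equation}\label{frame}
\xi_\pa=\sum_i(\xi_\pa u_i)\,\pa_i .
\end{equation}
If they were all regular, they would be locally nilpotent, and $\bar P$ would be a polynomial ring in $u$ over their common kernel. Lemma~\ref{least} excludes this. So some $\pa_i$ has a pole along a prime divisor $E\subset Y_0$, and $E$ is invariant under the two gradings.

\emph{Step 3: a test valuation.} Choose $x\in B_1$ with $m=\ord_Ex$ minimal. The rational map $Y_0\dashrightarrow\operatorname{Proj}B$ is defined at the generic point of $E$, so $h/x$ is regular and of rank $c$ there. By \eqref{frame}, each $\pa_i$ is a combination of the $\xi_\pa/x$ with coefficients regular along $E$. Hence some $\xi=\xi_\pa$ vanishes along $E$ to an order $m'$ with $0\leq m'<m$. Define a valuation by
\[
\nu(f)=\min_{j\geq0}\big(\ord_E(\xi^jf)-(m'+1)j\big).
\]

Near a general point of $E$, the function $\varpi=x^{1/m}$ is a local equation of $E$, and $\xi\varpi=0$. The field $\xi/\varpi^{m'}$ does not vanish there. So there are analytic coordinates $(\varpi,y,\dots)$ in which $\xi=\varpi^{m'}\pa/\pa y$. Elements of $\bar P$ are polynomials in $y$, and $\nu$ is the monomial valuation with $\nu(\varpi)=1$ and $\nu(y)=-1$. The coefficient of $\Omega$ in these coordinates is a unit that does not depend on $y$. Therefore $A(\nu)=1-1=0$.

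We have $\nu\geq m\geq1$ on $B_1$. Since $\xi u_i\in B_1$ and $m'+1\leq m$, we have $\nu(u_i)\geq0$. The local description also shows that $\nu\geq\ord_E-\deg_\xi$. In particular $\nu(\bar\ell)\geq-1$. The subspaces $x^j\bar P_{k-j}\subset \bar P_k$ show that $\Sigma(\ord_E)\geq1$. Using bases adapted to both $\ord_E$ and $\deg_\xi$, we get $\Sigma(\nu)\geq1+\Sigma(-\deg_\xi)$.

Now Lemma~\ref{ding} with $\sigma=1$ gives
\[
0\geq\kappa\big(1+\Sigma(-\deg_\xi)\big)-\eta+\mu .
\]
By Lemma~\ref{lnd}, $\mu\leq\eta$. If $\eta=0$, the same lemma shows that $\xi\bar P_1\neq0$. Then $\bar P_1=\bar R_1$ has a nonzero element of weight $t$, and this gives $\ell'$. \qed

\medskip

{\bf Proof of Theorem~\ref{main}.} By Proposition~\ref{large} and induction on $q$, it suffices to treat the case where $r=r_0\leq c$ and \eqref{cond} holds. Suppose that $X$ is not $K$ stable.

Apply Theorem~\ref{known} with $\eta=0$. It gives a special minimizer $v$ with $A(v)\leq rS(v)$. Let $t$ be the least admissible number that is at least $a_n$. By Proposition~\ref{small}, $t>a_n$ and $t>2A(v)/r$. Proposition~\ref{cap} then shows that $\mu=0$, so $A(v)=rS(v)$. It also gives a linear form $\ell$ with
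\[
v(\ell)=t>2S(v).
\]

Let $\gamma$ be the log canonical threshold of $\dv\ell$ on $X$, and let $\lambda_0>r$ be the constant of Proposition~\ref{small}(2). Choose a rational $\eta>0$ so small that
\[
\eta<\frac{c}{n+1},\qquad \Big(1-\frac\eta\gamma\Big)\lambda_0>r .
\]
Testing \eqref{lambda} on $v$, for this $\ell$ and $\eta$, gives $\lambda<r-2\eta$. That is, $\mu>\eta$.

Let $v'$ be the special minimizer given by Theorem~\ref{known} for $(X,\eta\dv\ell)$. Since $\mu>\eta$, Proposition~\ref{cap} shows that the number $a_n$ of $v'$ is admissible for $v'$. By Proposition~\ref{small}(2),
\[
\lambda=\frac{A(v')-\eta v'(\ell)}{S(v')}\geq\Big(1-\frac\eta\gamma\Big)\frac{A(v')}{S(v')}\geq\Big(1-\frac\eta\gamma\Big)\lambda_0>r .
\]
This contradiction proves the theorem. \qed

\end{document}
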